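\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{introthm}{Theorem}
\newcommand{\cP}{\mathcal P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\Z}{\mathbb Z}
\newcommand{\uf}{\mathrm{uf}}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fm}{\mathfrak m}
\newcommand{\sD}{\mathsf D}
\newcommand{\vt}{\vartheta}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Theta positivity of Wilson lines and Wilson loops}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a semisimple group of adjoint type and $\Sigma$ a marked surface. We prove the conjecture of Ishibashi and Oya that the Wilson lines and the traces of Wilson loops on the moduli space $\cP_{G,\Sigma}$ are Laurent polynomials with non-negative integral coefficients in every cluster chart. In fact they are non-negative integral combinations of theta functions. There is no restriction on the type of $G$, on the punctures, or on the self-intersections of the curve. For a simple loop, the Weyl orbit sums of the eigenvalues of the monodromy are single theta functions.
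\end{abstract}
\maketitle

\section{Introduction}
Traces of monodromies are the most basic functions on a moduli space of local systems. Fock and Goncharov \cite{FG} found that, for framed $PGL_n$-local systems on a marked surface $\Sigma$, they are positive Laurent polynomials in the coordinates attached to ideal triangulations. For any semisimple group $G$ of adjoint type, Goncharov and Shen \cite{GS19} constructed a cluster Poisson structure on the moduli space $\cP_{G,\Sigma}$ of framed local systems with pinnings. Each decorated triangulation gives a cluster chart, which we call a \emph{GS chart}. In higher rank these are only a small part of all cluster charts.

\subsection{The positivity conjecture}
A homotopy class $[c]$ of arcs between boundary intervals defines the \emph{Wilson line} $g_{[c]}:\cP_{G,\Sigma}\to G$, and a free loop $\gamma$ defines the \emph{Wilson loop} $\rho_\gamma$, with values in conjugacy classes. Ishibashi and Oya proved that suitable matrix coefficients of $g_{[c]}$, and the traces of $\rho_\gamma$, have non-negative coefficients in all GS charts \cite[Theorem 1, Corollary 2]{IO}. They conjectured the same for all cluster charts \cite[Conjecture 3]{IO}. We prove this conjecture.

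Throughout, $\Sigma$ admits an ideal triangulation without self-folded triangles. Arcs homotopic into a boundary interval are excluded, as is implicit in \cite{IO}: their Wilson line is the constant $\overline{w_0}$, whose trace can be negative.

\begin{introthm}\label{t:main}
Every finite-dimensional representation $V$ of $G$ has a basis with the following property. For every $\Sigma$, arc class $[c]$ and free loop $\gamma$, the matrix coefficients of $g_{[c]}$ in this basis and the function $\tr_V(\rho_\gamma)$ are Laurent polynomials with non-negative integral coefficients in every cluster chart of $\cP_{G,\Sigma}$.
\end{introthm}

\subsection{Theta positivity}
Call a regular function \emph{$\vt$-positive} if it is a finite $\Z_{\ge0}$-linear combination of the theta functions of Gross--Hacking--Keel--Kontsevich \cite{GHKK}. Such a function is positive in every cluster chart. Theorem \ref{t:main} is therefore a consequence of the next two results.

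\begin{introthm}\label{t:lines}
There are a basis $\Theta(G)$ of $\cO(G)$ and bases $\mathbb B(\lambda)$ of the irreducible modules $V(\lambda)$ such that:
\begin{enumerate}
\item the coproduct of $\cO(G)$ has structure constants in $\Z_{\ge0}$ with respect to $\Theta(G)$;
\item the matrix coefficients of $V(\lambda)$ in the basis $\mathbb B(\lambda)$ lie in $\Z_{\ge0}\Theta(G)$;
\item $\phi(g_{[c]})$ is $\vt$-positive for all $\phi\in\Theta(G)$, all $\Sigma$ and all $[c]$.
\end{enumerate}
\end{introthm}

For a dominant weight $\lambda$ of $G$, let $\sigma_\lambda$ be the class function whose restriction to the Cartan subgroup $H$ is $\sum_{\mu\in W\lambda}e^\mu$. Every character is a $\Z_{\ge0}$-linear combination of the $\sigma_\lambda$.

\begin{introthm}\label{t:loops}
\begin{enumerate}
\item The function $\sigma_\lambda(\rho_\gamma)$ is $\vt$-positive for all $\Sigma$, $\gamma$ and $\lambda$.
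\item If $\gamma$ is simple and bounds neither a disk nor a once-punctured disk, then $\sigma_\lambda(\rho_\gamma)$ is a theta function.
\end{enumerate}
\end{introthm}

By (2), part (1) is optimal: a class function is $\vt$-positive along all loops if and only if its restriction to $H$ has coefficients in $\Z_{\ge0}$.

\subsection{Earlier work and the method}
Ishibashi, Oya and Shen \cite{IOS} showed that the generalized minors of \emph{simple} Wilson lines are cluster variables up to frozen factors, hence universally positive. For $G=PGL_2$, the positivity of traces goes back to \cite{FG}, and Theorem \ref{t:loops} corresponds to results of D.~Thurston \cite{Thu} and Mandel--Qin \cite{MQ} on bracelets. Theta bases of representations were introduced in \cite[\S9]{GHKK} for $SL_n$; see \cite{CMMM} for the general mechanism. For Lusztig's canonical basis in symmetric type, the analogue of Theorem \ref{t:lines}(1) is due to Fang and He \cite{FH}.

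We unwind a curve in a finite covering, so that it lies in a polygon or an annulus, and identify the relevant theta functions there. To pass from a subsurface to a surface we use special cases of the valuative independence and extension theorems of Cheung--Magee--Mandel--Muller \cite{CMMM}, for which we include short proofs. To return from the covering we fold its scattering diagram, an idea used by Zhou \cite{Zhou} and Chen--Mandel--Qin \cite{CMQ}.

The folded diagram is identified by means of the Donaldson--Thomas transformation computed in \cite{GS18,GS19}. That computation leaves out the once-punctured closed surfaces; see \cite{FP} for partial results in type $A$. We treat these surfaces, for all $G$, by a minimum principle based on a tropical Ptolemy inequality.

\subsection*{Organization of the paper}
Section \ref{s:prelim} collects the results that we use. Section \ref{s:funct} studies $\vt$-positivity under restrictions and coverings. Theorems \ref{t:lines} and \ref{t:loops} are proved in Sections \ref{s:lines} and \ref{s:loops}. Appendix \ref{s:once} deals with once-punctured closed surfaces.

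\section{Wilson lines and theta functions}\label{s:prelim}
We follow the notation of \cite{IO}. All our objects are products over the simple factors of $G$, so we take $G$ simple. Triangulations have no self-folded triangles unless stated otherwise.

\subsection{Wilson lines in GS charts}
The seed of a decorated triangulation is the amalgamation of the seeds of its triangles. The following facts are in \cite[\S\S3.2, 3.3, 3.5, 4.3, 4.4, 4.6]{IO}.

Rescaling the pinning on a boundary interval by $H$ rescales the coordinates on that interval and no others. Under the gluing morphism $q$ along two boundary intervals, each coordinate on the new edge pulls back to a product of two frozen coordinates, and $q^*g_{[c_1]*[c_2]}=g_{[c_1]}g_{[c_2]}$.

A curve in minimal position turns left or right in each triangle that it crosses. After pull-back to $\prod_T\cP_{G,T}$, its Wilson line or loop is the product of the corresponding \emph{basic Wilson lines} $b_L\in B^+$ and $b_R\in B^-$. Passing a corner backwards replaces $b$ by $\overline{w_0}^{-1}b^{-1}\overline{w_0}$. A chart is \emph{adapted} to a turn if the dot of the triangle is at that corner. In an adapted chart,
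\begin{equation}\label{e:ev}
b_L=\Big(\prod_{s\in S}H^s(Y_s)\Big)\,\mathbb E^{s_1}H^{s_1}(Z_1)\cdots\mathbb E^{s_l}H^{s_l}(Z_l),
\end{equation}
where $(s_1,\dots,s_l)$ is a reduced word of $w_0$, $H^s=\varpi_s^\vee$ and $\mathbb E^s=x_s(1)$. The element $b_R$ has the same form with $\mathbb F^s=y_s(1)$ in place of $\mathbb E^s$. A variable appearing in $H^s$ has \emph{level} $s$. The $Y_s$ are the coordinates on the entrance side, the last variable of each level is on the exit side, and the others are the interior coordinates.

\subsection{Theta functions}
Fix a seed with indices $I\supset I_\uf$, exchange matrix $\ve$ and weights $d_j$. The lattice $N=\Z^I$ has the skew form $\{e_i,e_j\}=\ve_{ij}d_j$, and $\{X^n,X^{n'}\}=\{n,n'\}X^{n+n'}$. Put $N^+=\Z_{\ge0}^{I_\uf}\setminus\{0\}$ and $M=\operatorname{Hom}(\Z^{I_\uf},\mathbb R)$, and let $p(n)=\{n,-\}\in M$. Let $\fm$ be the maximal ideal of $\mathbb C[[X_i\mid i\in I_\uf]]$, and let $\widehat R$ be this ring with all Laurent monomials adjoined. We write $[X^n]f$ for a coefficient of $f\in\widehat R$.

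Let $\cU$ be the group of continuous automorphisms $u$ of $\widehat R$ with $u(X^n)\in X^n(1+\fm)$ for all $n$. It is pro-unipotent, and its Lie algebra is graded by $N^+$. Hence each $m\in M$ gives a unique factorization
\[
u=u_m^+\,u_m^0\,u_m^-,
\]
in which the logarithms of the factors have degrees with $m>0$, $m=0$ and $m<0$, respectively. Graded homomorphisms respect this factorization.

Let $\fp\in\cU$ be the path-ordered product of the cluster scattering diagram from the positive to the negative chamber. For generic $m$, the factor $\fp_m^-$ is the path-ordered product from the positive chamber to $m$. For arbitrary $m$ it agrees, to any given order, with the factor at a nearby generic point. Put $f_m=\fp_m^-(f)$. We use the following results of \cite[\S\S1, 3, 4, 6, 7]{GHKK}; see also \cite{Man} for (T2) and \cite{Mul,Qin} for (T4).
\begin{itemize}
\item[(T1)] $\log\fp=\{\mathsf h,-\}$ for a series $\mathsf h\in\fm$ canonically attached to the seed.
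\item[(T2)] There are theta functions $\vt_n\in X^n(1+\fm)$ for $n\in N$. Every $(\vt_n)_m$ has coefficients in $\Z_{\ge0}$, and $[X^{n'}](\vt_n)_{p(n')}=\delta_{n,n'}$. (A broken line with final exponent $n'$ ending near $p(n')$ cannot bend.)
\item[(T3)] For each cluster chart $X'$ there is $C\in GL(N)$ such that $(X'^n)_m=X^{Cn}$ for all $n$, whenever $m(Ce_i)>0$ for all $i\in I_\uf$. In particular $X'^n\in X^{Cn}(1+\fm)$. The theta functions that are Laurent polynomials form a set of universally Laurent functions which is independent of the seed.
\item[(T4)] Freezing the indices outside $J\subset I_\uf$ amounts to setting $X_j=0$, for $j\in I_\uf\setminus J$, in $\mathsf h$, $\fp(X^n)/X^n$ and $\vt_n/X^n$. The results depend only on the numbers $d_k$, $\{e_j,e_k\}$ and $\{n,e_k\}$ with $j,k\in J$. For $J=\{k\}$, the function $\vt_n$ becomes $X^n(1+X_k)^{\max(0,-\{n,e_k\}/d_k)}$. For a disjoint union of seeds, $\mathsf h$ is the sum and the theta functions are the products.
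\end{itemize}

By (T2), each $f\in\widehat R$ has a unique expansion
\begin{equation}\label{e:coef}
f=\sum_n\kappa_n(f)\vt_n,\qquad \kappa_n(f)=[X^n]f_{p(n)}.
\end{equation}
The $\vt_n$ with $\kappa_n(f)\ne0$ are the \emph{components} of $f$. It follows, as in \cite{Man}, that \emph{a Laurent polynomial $f$ is $\vt$-positive if and only if every $f_m$ has coefficients in $\Z_{\ge0}$}. Indeed, in this case no cancellation occurs in \eqref{e:coef}, so there are finitely many components and each is a Laurent polynomial. By (T3), $f$ is then positive in every cluster chart.

\subsection{The Donaldson--Thomas transformation}
Consider the birational automorphism of the space of framed local systems which applies the Dynkin involution, shifts the framings by one step along each boundary component, and acts by $w_0$ on the framing at each puncture. Let $\sD$ be this map or its inverse, the choice being fixed by the orientation conventions so that the following holds.

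\begin{thm}[\cite{GS19,GHKK,Shen}]\label{t:GS}
Suppose that $\Sigma$ has at least two marked points.\footnote{For the thrice-punctured sphere one can also argue as follows. Each puncture is the centre of a punctured digon, so $\sD$ is a cluster transformation by the result for the digon. The leading terms of the $\sD^*X_i$ are inherited from a covering, as in Lemma \ref{l:descent}(2).} Then $\sD$ is a cluster transformation, and $\sD^*X_i\in X_i^{-1}(1+\fm)$ for $i\in I_\uf$. The theta functions are Laurent polynomials and form a basis of $\cO(\cP_{G,\Sigma})$.
\end{thm}

By (T3), for such surfaces we have
\begin{equation}\label{e:DT}
\fp(\sD^*X_i)=X_i^{-1}\qquad(i\in I_\uf).
\end{equation}

\section{Restrictions and coverings}\label{s:funct}
In this section we develop the tools which move theta functions from one surface to another.

\subsection{Subsurfaces}
\begin{lem}\label{l:homog}
Let $f\in\cO(\cP_{G,\Sigma})$. Suppose that $\Sigma$ has at least two marked points, or that $f$ is $\vt$-positive. If $X_j$ has exponent $a$ in every monomial of $f$, then the same is true for every component of $f$.
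\end{lem}
\begin{proof}
If $f$ is $\vt$-positive, there is no cancellation and the claim is clear. Otherwise Theorem \ref{t:GS} applies. Order $N$ by the cone $N^+$. The function $\vt_n$ has the least exponent $n$, and a minimal $n$ with $\kappa_n(f)\neq0$ is an exponent of $f$. So $X_j$ has exponent at least $a$ throughout each component, and exactly $a$ if $j$ is frozen.

For the upper bound, take the chart $X'$ obtained by applying $\sD^{-1}$. Then $X_i\in X_i'^{-1}(1+\fm')$ for $i\in I_\uf$, so these $X_i^{-1}$ generate $\fm'$. By (T3), $X'^{n}(1+\fm')=X^{C'n}(1+\fm')$ for some $C'\in GL(N)$, and each theta function lies in one of these sets, with distinct $n$ for distinct functions. Thus the theta functions also have greatest exponents in the chart $X$, and these are distinct. Repeat the argument with a maximal one.
\end{proof}

A \emph{piece} of a triangulated surface $\Sigma$ is a marked surface $\Sigma_0$ obtained by gluing some of its triangles along some of their common edges. A coordinate of $\Sigma_0$ is \emph{inner} if it is unfrozen in $\Sigma_0$ or lies on a boundary interval of $\Sigma$. The inner coordinates are also coordinates of $\Sigma$. A Wilson line or loop of $\Sigma$ which stays in $\Sigma_0$ has the same expression in them on both surfaces.

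\begin{lem}\label{l:piece}
Let $f$ be as in the first two sentences of Lemma \ref{l:homog}, and suppose that it involves only inner coordinates of a piece $\Sigma_0$. Then its components involve only inner coordinates, and its theta expansions on $\Sigma$ and on $\Sigma_0$ coincide.
\end{lem}
\begin{proof}
The first claim is Lemma \ref{l:homog}. Hence a component does not change when we freeze the indices outside the unfrozen set $J$ of $\Sigma_0$. The entries $\ve_{ik}$ with $i$ inner and $k\in J$ are the same on both surfaces. By (T4), each component is a theta function of $\Sigma_0$.
\end{proof}

\begin{lem}\label{l:cut}
The pull-back by a gluing morphism $q:\cP_{G,\Sigma_1}\times\cP_{G,\Sigma_2}\to\cP_{G,\Sigma}$ preserves $\vt$-positivity.
\end{lem}
\begin{proof}
Let $J$ consist of the unfrozen indices off the glued edge. Fix a functional on $\Z^J$ and an order $r$. Extend the functional to $m\in M$ by very large positive values on the glued edge. Modulo $\fm^r$, the factor $\fp_m^-$ then has only degrees in $\Z^J$. By (T4) it equals the corresponding factor of the seed in which the edge is frozen. So a $\vt$-positive function remains so for that seed. The monomial map $q^*$ preserves the pairings with the $e_k$, $k\in J$, and hence sends theta functions of that seed to theta functions.
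\end{proof}

\subsection{Coverings}
Let $\pi:\Sigma'\to\Sigma$ be a finite covering, branched at most at the punctures, and lift a decorated triangulation to $\Sigma'$. The pull-back of local systems induces the specialization $\pi_*:X'_j\mapsto X_{\pi(j)}$. We say that $u'\in\cU'$ \emph{descends} to $u\in\cU$ if $\pi_*u'=u\pi_*$.

\begin{lem}\label{l:descent}
\begin{enumerate}
\item If $u'$ descends to $u$, then its three factors at $m\circ\pi$ descend to those of $u$ at $m$.
\item If \eqref{e:DT} holds on $\Sigma'$, then $\pi_*\fp'^{-1}(X_j'^{-1})=\sD^*X_{\pi(j)}$ for all unfrozen $j$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The automorphisms which descend form a subgroup. Its Lie algebra consists of the derivations preserving $\ker\pi_*$. This ideal is homogeneous for the grading by $N$, so the Lie algebra is graded by $N^+$, and descent is a graded homomorphism. Now factorize inside the subgroup.

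(2) The rational function $X'_j\cdot\sD^*X'_j$ is a power series, so it is regular at the origin and can be specialized term by term. Each of the three operations defining $\sD$ commutes with the pull-back of a generic framed local system. Thus $\pi_*\sD^*X'_j=\sD^*X_{\pi(j)}$.
\end{proof}

\begin{thm}\label{t:cover}
The identity \eqref{e:DT} holds for every marked surface, and $\fp'$ descends to $\fp$ for every covering.
\end{thm}
\begin{proof}
For closed surfaces, \eqref{e:DT} holds by Theorem \ref{t:GS} and Proposition \ref{p:once}. All variables are unfrozen, so Lemma \ref{l:descent}(2) gives the descent.

If $\partial\Sigma\ne\emptyset$, let $\Sigma^+$ be obtained by attaching a triangle to each boundary interval. The covering extends to $\Sigma^+$. Theorem \ref{t:GS} applies to $\Sigma^+$ and to its covering, so the descent holds on the unfrozen variables of $\Sigma^+$. These include all the variables of $\Sigma$, and freezing by (T4) gives the descent for $\Sigma$.

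It remains to check \eqref{e:DT} when the only marked point is on the boundary. Apply the descent and Lemma \ref{l:descent}(2) to a double covering.
\end{proof}

\begin{cor}\label{c:cover}
If $f$ is $\vt$-positive on $\Sigma'$, then $\pi_*f$ is $\vt$-positive on $\Sigma$.
\end{cor}
\begin{proof}
We have $(\pi_*f)_m=\pi_*(f_{m\circ\pi})$ for every $m\in M$.
\end{proof}

Take an arc in minimal position, or a loop in minimal position which turns in both directions. Glue the triangles that it crosses into a chain, with one copy for each crossing. The result $\Sigma_0$ is a polygon, or an annulus with marked points on both boundary components.

\begin{lem}\label{l:unwind}
The surface $\Sigma_0$ is a piece of a finite covering $\Sigma'$ of $\Sigma$ which has at least two marked points.
\end{lem}
\begin{proof}
The dual graph of $\Sigma_0$ immerses in that of $\Sigma$. An immersion of finite graphs extends to a finite covering \cite[\S6]{Sta}, and this gives $\Sigma'$. If $\Sigma'$ has only one marked point, then its genus is positive. In that case pass to a connected double covering which is trivial over $\Sigma_0$ and along the peripheral loop.
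\end{proof}

\section{Theta positivity of Wilson lines}\label{s:lines}
In this section we construct the bases of Theorem \ref{t:lines} on a quadrilateral, and then transport them to other surfaces.

\subsection{Bases of $\cO(G)$ and $V(\lambda)$}
Let $Q$ be a quadrilateral, and let $g_Q$ be the Wilson line between two opposite sides. Choose the diagonal and an adapted chart so that $g_Q=b_Rb_L$. By \eqref{e:ev},
\begin{equation}\label{e:gauss}
g_Q=y_{s'_1}(t'_1)\cdots y_{s'_l}(t'_l)\;h\;x_{s_1}(t_1)\cdots x_{s_l}(t_l).
\end{equation}
Here $(t',h,t)$ is related by an invertible monomial transformation to the coordinates in the interior and on the two chosen sides. In particular, those coordinates form a birational chart of $G$. Define
\[
\Theta(G)=\{\phi\in\cO(G)\mid \phi(g_Q)\text{ is a theta function on }\cP_{G,Q}\}.
\]
For a dominant $\lambda$, let $\cO(G)^\lambda$ be the space of $\phi$ with $\phi(u_-kg)=k^\lambda\phi(g)$ for $u_-\in U^-$ and $k\in H$. The map $v\mapsto\phi_v=\langle f_\lambda,(-)v\rangle$, where $f_\lambda$ is the highest weight coordinate, is an isomorphism $V(\lambda)\cong\cO(G)^\lambda$.

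\begin{prop}\label{p:basis}
The set $\Theta(G)$ is a basis of $\cO(G)$, and $\mathbb B(\lambda)=\{v\mid\phi_v\in\Theta(G)\}$ is a basis of $V(\lambda)$. Moreover $\phi(1)\in\Z_{\ge0}$ for $\phi\in\Theta(G)$.
\end{prop}
\begin{proof}
Attach triangles to the other two sides of $Q$ to get a hexagon $Q^+$. The morphism $g_Q:\cP_{G,Q^+}\to G$ is smooth and surjective. Indeed, its value determines the four flags of $Q$, and it remains to choose two more flags in non-empty open sets, together with four pinnings.

Let $\phi\in\cO(G)$. By Lemma \ref{l:piece}, each component of $\phi(g_Q)$ on $Q^+$ is a theta function of $Q$ and a rational function of $g_Q$. It is regular on $\cP_{G,Q^+}$, hence regular on $G$. So $\Theta(G)$ spans $\cO(G)$, and it is linearly independent.

Let $K$ index the coordinates on the entrance side, inside the first triangle and on the diagonal. By \eqref{e:ev} we have $g_Q=u_-kb$. The element $u_-k$ depends only on the variables in $K$ and ranges over a dense subset of $B^-$. The $k^\lambda$ are monomials in these variables, and $b$ depends only on the others. Thus $\phi\in\cO(G)^\lambda$ if and only if every monomial of $\phi(g_Q)$ has the same exponents in $K$ as $k^\lambda$. By Lemma \ref{l:homog} this property passes to the components, so $\mathbb B(\lambda)$ is a basis.

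Finally, for $\phi\in\Theta(G)$ the function $\phi(g_Q)$ is a polynomial in $t,t'$ and a Laurent polynomial in $h$, with coefficients in $\Z_{\ge0}$. Evaluate it at $t=t'=0$, $h=1$.
\end{proof}

\subsection{A proof of Theorem \ref{t:lines}}
Let $\phi\in\Theta(G)$, and write
\[
\phi(gg')=\sum_{\psi\in\Theta(G)}\psi(g)\,\phi_\psi(g').
\]
Let $[c]$ join two distinct sides of a polygon $\Pi$. Glue the exit side of $Q$ to the entrance side of $\Pi$, and let $[\hat c]$ be the concatenated arc. Its two end sides have no common vertex, so they span a quadrilateral which is a piece for some triangulation. By Lemma \ref{l:piece} and (T3), $\phi(g_{[\hat c]})$ is a theta function. By Lemma \ref{l:cut}, its pull-back
\[
\sum_\psi\psi(g_Q)\,\phi_\psi(g_{[c]})
\]
is $\vt$-positive on $Q\sqcup\Pi$. The $\psi(g_Q)$ are distinct theta functions. By (T4), \emph{each $\phi_\psi(g_{[c]})$ is $\vt$-positive on $\Pi$}.

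Taking $\Pi=Q$ gives $\phi_\psi\in\Z_{\ge0}\Theta(G)$, which is (1). For $b\in\mathbb B(\lambda)$ we have
\[
\phi_b(gg')=\sum_{a\in\mathbb B(\lambda)}\phi_a(g)\,\langle a^*,g'b\rangle,
\]
so (2) is a special case of (1). Since $\phi=\sum_\psi\psi(1)\phi_\psi$ and $\psi(1)\in\Z_{\ge0}$, assertion (3) holds for polygons.

For a general $\Sigma$ and $[c]$, take the polygon $\Sigma_0$ and the covering $\Sigma'$ of Lemma \ref{l:unwind}. Let $[c']$ be the lift of $[c]$ which runs through $\Sigma_0$. The function $\phi(g_{[c']})$ is regular on $\cP_{G,\Sigma'}$ and $\vt$-positive on $\Sigma_0$. By Lemma \ref{l:piece} it is $\vt$-positive on $\Sigma'$. By Corollary \ref{c:cover}, so is $\phi(g_{[c]})=\pi_*\phi(g_{[c']})$ on $\Sigma$.\qed

\section{Theta positivity of Wilson loops}\label{s:loops}
In this section we compute theta coefficients of class functions of $\rho_\gamma$ by means of a Hamiltonian flow.

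\subsection{The Cartan parts of basic Wilson lines}
Let $(\,,)$ be the invariant form with $(\alpha_s,\alpha_s)=2d_s$. For a weight $\mu$ of $G$, define $\mu^\flat\in\operatorname{Lie}H$ by $\alpha(\mu^\flat)=(\mu,\alpha)$. Write $h(b)\in H$ for the Cartan part of $b\in B^\pm$.

\begin{lem}\label{l:flow}
Let $b$ be a basic Wilson line on a triangle. Then $h(b)^\mu$ is a Laurent monomial in every GS chart. The time-$z$ flow of $\{\log h(b)^\mu,-\}$ changes only the entrance and exit pinnings. With $k=\exp(z\mu^\flat/2)$, it acts by $b\mapsto kbk^{-1}$ for a left turn and by $b\mapsto k^{-1}bk$ for a right turn.
\end{lem}
\begin{proof}
The function $h(b)^\mu$ is regular and invertible, and it is a monomial in an adapted chart. So it is a monomial in every chart, with coefficient $1$ by (T3).

Consider a left turn in an adapted chart. By \eqref{e:ev}, $h(b)^{\alpha_{s'}}$ is the product of the variables of level $s'$. In the elementary quiver of a letter $s$ \cite[Appendix B]{IO}, the sum $\eta$ of the basis vectors of level $s'$ satisfies
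\[
\{\eta,e_{s^L}\}=-\{\eta,e_{s^R}\}=(\alpha_{s'},\alpha_s)/2,
\]
and it pairs trivially with the other vertices. After amalgamation these contributions cancel at the interior vertices. A vertex on the third side is joined to the vertices of \eqref{e:ev} by one incoming and one outgoing arrow at the same level, so it also pairs trivially with $\eta$. Hence the flow multiplies $Y_s$ by $k^{\alpha_s}$, divides the last variable of level $s$ by $k^{\alpha_s}$, and fixes all the others. This is the assertion for a left turn. For a right turn, apply $b\mapsto\overline{w_0}^{-1}b^{-1}\overline{w_0}$.
\end{proof}

For a loop with $\rho_\gamma=b_0b_1\cdots b_a$, put $h_\gamma=\prod_\nu h(b_\nu)$. Then $h_\gamma^\mu=X^{n_\mu}$, where $n_\mu\in\Z^{I_\uf}$ is linear in $\mu$. The flow of $\{\log h_\gamma^\mu,-\}$ multiplies $X^n$ by $e^{z\{n_\mu,n\}}$. It is the composite of the flows in Lemma \ref{l:flow}. A rescaling $(b_\nu,b_{\nu+1})\mapsto(b_\nu k^{-1},kb_{\nu+1})$ of the two pinnings at an edge acts trivially on $\cP_{G,\Sigma}$. Therefore:
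\begin{equation}\label{e:cancel}
\text{the contributions at an edge between two equal turns cancel.}
\end{equation}

\subsection{Loops parallel to the boundary}
Call $(\Sigma,\gamma)$ \emph{standard} if $\Sigma$ is unpunctured and not a disk, and $\gamma$ is parallel to a boundary component with exactly one marked point. Let $T_0$ be the triangle adjacent to this component. The loop goes around the marked point, except for one opposite turn in $T_0$. Reversing $\gamma$ only replaces $\sigma_\lambda$ by $\sigma_{-w_0\lambda}$. So we may assume that $b_0\in B^-$ is this turn and that $b_1,\dots,b_a\in B^+$.

\begin{lem}\label{l:standard}
Let $(\Sigma,\gamma)$ be standard, $\phi$ a class function, $f=\phi(\rho_\gamma)$, and $\mu$ an antidominant weight.
\begin{enumerate}
\item Every exponent $n$ of $f$ satisfies $\{n_\mu,n\}\le0$. If $\mu$ is regular, the terms with equality add up to $\phi(h_\gamma)$.
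\item For each $s$ there is $j\in I_\uf$ with $\{n_\nu,e_j\}=-(\nu,\alpha_s)$ for all weights $\nu$. Also $\{n_\nu,n_{\nu'}\}=0$ for all $\nu,\nu'$.
\item $\kappa_{n_\mu}(f)$ is the coefficient of $e^\mu$ in $\phi|_H$.
\end{enumerate}
\end{lem}
\begin{proof}
By \eqref{e:cancel}, the flow of $\log h_\gamma^\nu$ is realized by rescaling only two pinnings of $T_0$, so that
\[
b_0\mapsto\exp(-z\nu^\flat)\,b_0\,\exp(z\nu^\flat).
\]
Any other passage of $\gamma$ through $T_0$ uses the same corner backwards and contributes $\overline{w_0}^{-1}b_0^{-1}\overline{w_0}$. The remaining $b_i$ do not move. Thus $h_\gamma$ is invariant. Taking for $j$ the variable of level $s$ on the entrance side of $b_0$, we obtain (2).

For $\nu=\mu$, all the $b_i$ converge as $z\to+\infty$, and hence so does $f$. If $\mu$ is regular, then $b_0$ tends to $h(b_0)$. The product then tends to an element of $B^+$ with Cartan part $h_\gamma$. This proves (1).

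Let $m=p(n_\mu)$. By (1), $f_m-f$ has only exponents with $m<0$, whereas $m(n_\mu)=0$. So $\kappa_{n_\mu}(f)=[X^{n_\mu}]f$ by \eqref{e:coef}. By (2), and by (1) applied to a regular weight, this equals $[X^{n_\mu}]\phi(h_\gamma)$. The map $\nu\mapsto n_\nu$ is injective by (2), and (3) follows.
\end{proof}

\begin{prop}\label{p:annulus}
If $\gamma$ is the core of an unpunctured annulus, then $\sigma_\lambda(\rho_\gamma)$ is a theta function.
\end{prop}
\begin{proof}
By Lemma \ref{l:piece} we may assume that the annulus $A$ has one marked point on each boundary component. Attach a triangle to each boundary interval to get $A^+$. By Lemma \ref{l:piece} again, a component $\vt$ of $\sigma_\lambda(\rho_\gamma)$ is regular on $\cP_{G,A^+}$ and involves only the interior coordinates of $A$. So it is a $G$-invariant rational function of the monodromy and the two flags of $A$, that is, on $G\times(G/B^+)^2$.

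The variety of rigidified objects of $\cP_{G,A^+}$ maps smoothly onto $G\times(G/B^+)^2$, since the two extra flags can always be chosen generic. Hence $\vt$ is regular on $G\times(G/B^+)^2$. As $G/B^+$ is projective, $\vt=\phi(\rho_\gamma)$ for a class function $\phi$.

Exactly one coefficient $\kappa_n(\vt)$ is non-zero, and it equals $1$. By Lemma \ref{l:standard}(3), $\phi$ is one of the $\sigma_{\lambda'}$. Thus all components of $\sigma_\lambda(\rho_\gamma)$ have the form $\sigma_{\lambda'}(\rho_\gamma)$. These functions are linearly independent, and the claim follows.
\end{proof}

\subsection{A proof of Theorem \ref{t:loops}}
(1) A contractible loop gives a positive constant. If $\gamma$ always turns in the same direction, then $\sigma_\lambda(\rho_\gamma)=\sum_{\mu\in W\lambda}X^{n_\mu}$, and $p(n_\mu)=0$ by \eqref{e:cancel}. These monomials are fixed by every $\fp_m^-$, so they are $\vt$-positive.

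Otherwise take the annulus $\Sigma_0$ and the covering $\Sigma'$ of Lemma \ref{l:unwind}, and let $\gamma'$ be the core of $\Sigma_0$. By Proposition \ref{p:annulus} and Lemma \ref{l:piece}, $\sigma_\lambda(\rho_{\gamma'})$ is a theta function on $\Sigma'$. Now apply Corollary \ref{c:cover}.

(2) We first reduce to a standard pair. On each side of $\gamma$ from which a marked point can be reached, push $\gamma$ to a marked point along a simple path, taking the paths to have disjoint interiors. The resulting one or two edges cut out an unpunctured surface $\Sigma_0$ in which $\gamma$ is parallel to a boundary component.

Extend these edges to a triangulation, allowing self-folded triangles for the moment. Such a triangle lies outside $\Sigma_0$, and flipping its outer edge removes it without creating a new one. If that edge bounds $\Sigma_0$, we first add the triangle, cut along its inner edge, to $\Sigma_0$. This makes $\Sigma_0$ a piece of $\Sigma$. For a suitable triangulation, $\Sigma_0$ in turn has a standard piece. By (1) and Lemma \ref{l:piece}, we may assume that $(\Sigma,\gamma)$ is standard.

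Let $f=\sigma_\lambda(\rho_\gamma)$, and let $m=p(n_{\mu_0})$ with $\mu_0$ regular antidominant. By Lemma \ref{l:standard}(1), $f_m-\sigma_\lambda(h_\gamma)$ has only exponents with $m<0$.

On the other hand, $\sD$ changes the underlying local system only by the Dynkin involution. So $f=\sD^*f'$ with $f'=\sigma_{-w_0\lambda}(\rho_\gamma)$, and \eqref{e:DT} gives $\fp(f)=f'(X^{-1})$. By Lemma \ref{l:standard}(1), all its exponents have $m\ge0$. The same then holds for $f_m=(\fp_m^+\fp_m^0)^{-1}\fp(f)$. Hence
\[
f_m=\sum_{\mu\in W\lambda}X^{n_\mu}.
\]
Since $f$ is $\vt$-positive, each component is $\vt_{n_\mu}$ for some $\mu\in W\lambda$, and has coefficient $1$.

Suppose that $(\mu,\alpha_s)>0$ for such a $\mu$, and take $j$ as in Lemma \ref{l:standard}(2). Then $\{n_\mu,e_j\}<0$. By (T4), the monomial $X^{n_\mu+e_j}$ occurs in $\vt_{n_\mu}$, hence in $f$. But $m(n_\mu+e_j)=-(\mu_0,\alpha_s)>0$, which contradicts Lemma \ref{l:standard}(1). So $\mu=w_0\lambda$, and $f=\vt_{n_{w_0\lambda}}$.\qed

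\appendix
\section{Once-punctured closed surfaces}\label{s:once}
In this appendix $\Sigma$ is closed and has one puncture. It has no frozen variables, and no self-folded triangle can occur, so every edge can be flipped. From Section \ref{s:funct} we use only Lemma \ref{l:descent}.

\begin{prop}\label{p:once}
The identity \eqref{e:DT} holds on $\Sigma$.
\end{prop}

We do not claim that $\sD$ is a cluster transformation, which is false for $PGL_2$.

\subsection{Defects}
Let $\pi:\Sigma'\to\Sigma$ be an unbranched double covering with deck involution $\tau$. Theorem \ref{t:GS} applies to $\Sigma'$. By Lemma \ref{l:descent}(2), $\fp'$ descends to an element $\bar\fp$ with $\bar\fp(\sD^*X_i)=X_i^{-1}$. We must show that $\bar\fp=\fp$. The series $\mathsf h'$ of (T1) is $\tau$-invariant, and $\{\pi n,\pi n'\}=\{n+\tau n,n'\}$. Hence
\begin{equation}\label{e:ham}
\log\bar\fp=\tfrac12\{\pi_*\mathsf h',-\}.
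\end{equation}

A point of $n^\perp\subset M$ is \emph{generic} if the only lattice vectors that it annihilates are proportional to $n$. Call $n\in N^+$ a \emph{defect} of a GS chart if $p(n)\ne0$ and there are generic points $m\in n^\perp$, converging to $p(n)$, at which $\log\fp_m^0$ and $\log\bar\fp_m^0$ have different components of degree $n$.

If $\bar\fp\ne\fp$, then a defect exists. Indeed, take $n$ of least total degree at which $\log\fp$ and $\log\bar\fp$ differ. Then $p(n)\ne0$ by (T1) and \eqref{e:ham}. The difference is central modulo higher degrees, so it appears in the middle factors at every $m\in n^\perp$.

We use the dual cluster charts $(A_j)$ on the space of decorated local systems for the simply-connected cover of $G$ \cite{GS19}. They have the same quivers and are related by the same mutations, and $X_k=\prod_jA_j^{\ve_{kj}}$. To $n\in N$ we attach the monomial valuation with $\val A_j=d_jn_j$, so that $\val X_k=\{e_k,n\}$. In another chart, define the \emph{transform} $n'$ of $n$ by $\val A'_j=d_jn'_j$. A mutation at $k$ changes only the $k$-th coordinate, by
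\begin{equation}\label{e:trop}
n'_k=-n_k+\min\Big(\sum_i[\ve_{ik}]_+n_i,\ \sum_i[-\ve_{ik}]_+n_i\Big).
\end{equation}

\begin{lem}\label{l:defect}
If two decorated triangulations agree outside a quadrilateral, then the transform of a defect is a defect.
\end{lem}
\begin{proof}
Let $J$ be the set of indices interior to the quadrilateral. The two charts are related by mutations in $J$ \cite{GS19}. Their lifts are related by mutations in the two copies of $J$, which are not joined by arrows. By (T4) and \eqref{e:ham}, $\log\fp$ and $\log\bar\fp$ agree in the degrees in $\Z^J$. So a defect $n$ is not in $\Z^J$, and a generic $m\in n^\perp$ annihilates no non-zero vector of $\Z^J$.

We recall the mutation invariance of the scattering diagram \cite[Theorem 1.24]{GHKK}. A mutation at $k$ acts on $M$ by the max-plus tropicalization $T_k$ of the cluster Poisson transformation, which is linear on each side of $e_k^\perp$. If $\pm m(e_k)>0$, the dual linear map on $N$ is given by $n'_k=-n_k+\sum_i[\mp\ve_{ik}]_+n_i$. It preserves the skew form and carries $\fp_m^0$ to the middle factor of the new seed at $T_k(m)$.

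The points $m$ in the definition of a defect avoid all the bending hyperplanes of our mutation sequence. After passing to a subsequence, they all give the same signs, and hence the same composite linear map $L$ on $N$. They converge to $p(n)$, so these signs select the minima in \eqref{e:trop}. Thus $Ln=n'$, and the images of the points $m$ are generic points of $n'^\perp$ converging to $p(n')$.

The points $m\circ\pi$ likewise avoid the bending hyperplanes on $\Sigma'$. The coordinate changes on $\Sigma'$ and $\Sigma$ are compatible with $\pi_*$. So are their tropicalizations, and hence the linear map upstairs covers $L$. By Lemma \ref{l:descent}(1), $L$ also carries $\bar\fp_m^0$ to the corresponding factor for the new chart. Therefore the two middle factors still differ, now in degree $n'$. In particular $n'\in N^+$, and $n'$ is a defect.
\end{proof}

\subsection{A tropical Ptolemy inequality}
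Let $\omega$ be the sum of the positive roots. A decorated flag determines a vector in the self-dual module $V(\omega)$. For an edge $e$, let $\Lambda(e)$ be the invariant pairing of the vectors at its two ends. Up to sign, it is the square of the product of the coordinates $A_j$ on $e$. Given $n\in N$, put $\ell(e)=\val\Lambda(e)$.

\begin{lem}\label{l:ptolemy}
Let $e,e'$ be the diagonals of a quadrilateral with sides $e_1,\dots,e_4$ in cyclic order, where $e$ belongs to the triangulation. Then
\[
\ell(e)+\ell(e')\le\tfrac12\big(\ell(e_1)+\ell(e_2)+\ell(e_3)+\ell(e_4)\big).
\]
If equality holds, then $\val X_j=0$ for every $j$ interior to the quadrilateral.
\end{lem}
\begin{proof}
The vanishing of these valuations is preserved by mutations at interior indices, so we may use the adapted chart of \eqref{e:gauss}. The four flags can be written in cyclic order as
\[
B^+,\quad u_+B^-,\quad B^-,\quad u_-^{-1}B^+,
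\]
with $e$ joining $B^+$ to $B^-$. Here $u_+=\prod_kx_{s_k}(t_k)$ and $u_-=\prod_iy_{s'_i}(t'_i)$, where we have absorbed $h$ into the parameters. The products $t_kt'_i$ with $s_k=s'_i$ generate the same group of monomials as the interior coordinates. Pairing the corresponding vectors gives, up to signs,
\begin{align*}
\frac{\Lambda(e)\Lambda(e')}{\Lambda(e_1)\Lambda(e_3)}&=F:=\Delta_{-\omega,-\omega}(u_-u_+),\\
\frac{\Lambda(e_2)\Lambda(e_4)}{\Lambda(e_1)\Lambda(e_3)}&=F_0:=\Delta_{-\omega,\omega}(u_-)\,\Delta_{\omega,-\omega}(u_+).
\end{align*}
The polynomial $F$ has non-negative coefficients, by \cite[Theorem 1]{IO}, whose bases consist of weight vectors. By \cite[Lemma 6.4]{BZ}, $F_0=\prod_kt_k^{r_k}\prod_it_i'^{\,r'_i}$ with all $r_k,r'_i>0$.

Decompose $F$ according to the weight between $u_-$ and $u_+$. The weights $-\omega$, $-\omega+\alpha_s$ and $\omega$ show that $F$ contains the monomials $1$, all $t_kt'_i$ with $s_k=s'_i$, and $F_0$. Thus
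\[
\val F\le\min(0,\val F_0)\le\tfrac12\val F_0,
\]
which is the asserted inequality.

If equality holds, then $\val F=\val F_0=0$, and so $\val(t_kt'_i)\ge0$ whenever $s_k=s'_i$. Comparing weights, we have $R_s:=\sum_{s_k=s}r_k=\sum_{s'_i=s}r'_i$. Hence
\[
0=\val F_0=\sum_s\ \sum_{s_k=s'_i=s}\frac{r_kr'_i}{R_s}\val(t_kt'_i).
\]
All the summands must therefore vanish.
\end{proof}

\subsection{A proof of Proposition \ref{p:once}}
Suppose that $\bar\fp\ne\fp$. A defect lies in $N^+$, so the sum $\sum_e\ell(e)$ over the edges of its triangulation is a non-negative integer. Choose a GS chart and a defect $n$ for which this sum is least.

By Lemma \ref{l:defect}, the flip $e'$ of any edge $e$ satisfies $\ell(e')\ge\ell(e)$. Now add the inequalities of Lemma \ref{l:ptolemy} over all edges. Each edge occurs four times as a side, so
\[
2\sum_e\ell(e)\le\sum_e\big(\ell(e)+\ell(e')\big)\le2\sum_e\ell(e).
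\]
Equality therefore holds in every quadrilateral. Each index is interior to one of them, so $\{e_j,n\}=\val X_j=0$ for all $j$. This contradicts $p(n)\ne0$.\qed

\end{document}
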